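\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\newcommand\Lin{\operatorname{\bf Lin}}
\newcommand\Set{\operatorname{\bf Set}}
\newcommand\Met{\operatorname{\bf Met}}
\newcommand\id{\operatorname{id}}
\newcommand\ca{\mathcal{A}}
\newcommand\ck{\mathcal{K}}
\newcommand\cl{\mathcal{L}}
\newcommand\bC{\mathbf{C}}
\newcommand\bG{\mathbf{G}}
\newcommand\bH{\mathbf{H}}
\newcommand\bN{\mathbf{N}}
\newcommand\ind{\downarrow}


\begin{document}
\title[Categoricity in metric classes and accessible categories]
{Categoricity in metric abstract elementary classes and accessible categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
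Assuming a proper class of strongly compact cardinals, we prove Shelah's eventual categoricity conjecture for every accessible category with directed colimits which has a faithful functor to complete metric spaces preserving directed colimits. This includes all metric abstract elementary classes and all accessible categories with concrete directed colimits.
\end{abstract}

\maketitle

\section{Introduction}
Shelah's Categoricity Conjecture, in its eventual form, says that a class which is categorical in arbitrarily large cardinals is categorical in all sufficiently large ones. Beke and Rosick\'y \cite{BR} stated it for accessible categories, with presentability ranks in place of cardinalities. They asked about its status along their hierarchy of accessible categories with directed colimits. The third of its four levels consists of the categories having a faithful functor to sets which preserves directed colimits.

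We treat a larger class, in which sets are replaced by complete metric spaces. Our main result, Theorem \ref{main}, proves the conjecture for this class from a proper class of strongly compact cardinals. Under this hypothesis it settles the third level of the hierarchy, and also the conjecture for metric abstract elementary classes (Corollary \ref{cor}). No amalgamation, homogeneity or continuity of types is assumed, and the categoricity cardinals may be limit cardinals of any cofinality.

For abstract elementary classes, the conjecture was proved under the same hypothesis by Shelah and Vasey \cite{SV}, after the successor case had been treated in \cite{MS} and \cite{Bo}. A proof in ZFC is given in the recent preprint \cite{O}. These theorems concern classes whose directed colimits are unions, which excludes even Hilbert spaces. In the metric setting, categoricity transfers were obtained for compact classes \cite{BY}, \cite{SU} and for homogeneous ones \cite{HH}. Vasey \cite{V} asked whether the theorem of \cite{SU} extends to a category-theoretic setting. Esp\'indola has announced a classification of categoricity spectra of all accessible categories with directed colimits under the singular cardinal hypothesis \cite{E}; we make no use of that preprint.

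The main task is to turn a pair of orthogonal types into arbitrarily large objects which are not saturated. Two ideas for this come from the outline of \cite{O}: that extensions controlled by a marked tuple should again form a class to which the theory applies, and that boundary isomorphisms can be lifted by a tree argument. The proofs in \cite{O} rest on finite supports and on a pregeometry, and we have neither. We use instead that complete ultrapowers commute with short colimits, together with a metric construction of types whose independence survives colimits (Proposition \ref{cont}). Neither \cite{SV} nor \cite{O} is used as a premise. Other borrowed ideas are credited where they occur.

\section{Accessible categories and ultrapowers}
We assume throughout that there is a proper class of strongly compact cardinals, and write $\kappa^*$ for the least one above $\kappa$. We use Solovay's theorem that, for $\kappa$ strongly compact, $\theta^{<\kappa}=\theta$ for regular $\theta\geq\kappa$ and $2^\chi=\chi^+$ for singular strong limit $\chi>\kappa$ (see \cite{J}, Chapter 20).

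The \textit{size} of an object is the least infinite $\theta$ such that the object is $\theta^+$-presentable. A category is \textit{$\theta$-categorical} if it has exactly one object of size $\theta$ up to isomorphism. For big $\theta$, in the presence of directed colimits, this is Definition 6.1 of \cite{BR}. A category is \textit{unboundedly categorical} if it is $\theta$-categorical for arbitrarily large $\theta$.

Until Theorem \ref{main}, the letters $\ck$, $\cl$ denote accessible categories with directed colimits whose morphisms are monomorphisms. Functors between them preserve directed colimits.

Let $\ck$ be $\lambda$-accessible and let $\ca$ be a small full subcategory representing its $\lambda$-presentable objects. We identify $\ck$ with the full subcategory of $\lambda$-flat functors in $\Set^{\ca^{\rm op}}$ (see \cite{AR}, 2.24--2.26). So objects are many-sorted structures and morphisms are injective. We write $|M|$ for the cardinality of $M$. The colimit of a directed family of subobjects $M_i\subseteq N$ is the least subobject containing all of them, and is denoted $\bigvee M_i$. It is their union if the family is $\lambda$-directed, but may be bigger in general. \textit{Continuous} chains are those which take colimits at limit ordinals.

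A cardinal $\kappa$ \textit{suits} $\ck$ if it is strongly compact and exceeds both $\lambda$ and the number of morphisms of $\ca$. Once such a $\kappa$ is fixed, \textit{small} means of cardinality less than $\kappa$, \textit{large} means not small, and ultrafilters are $\kappa$-complete.

\begin{rem}\label{size}
(1) For $\theta\geq\lambda$, the objects of size at most $\theta$ are the directed colimits of at most $\theta$ many $\lambda$-presentable objects (see the proof of \cite{BR}, 4.2). If $\theta^\lambda=\theta$ and $\ca$ has at most $\theta$ morphisms, they are the objects of cardinality at most $\theta$, by the downward L\"owenheim--Skolem theorem.

(2) Let $\theta\geq\kappa$. Put $\delta=\theta$ if $\theta$ is regular, and let $\delta$ be the ordinal $\theta+\kappa$ otherwise. The colimit of a strictly increasing $\delta$-chain of objects of size at most $\theta$ has size exactly $\theta$. In the first case it is not $\theta$-presentable. In the second it has cardinality at least $\theta$, and we apply (1) and Solovay's theorem. Hence, in a big enough object, each subobject of size at most $\theta$ is properly contained in one of size $\theta$.

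(3) Since $\lambda$-flatness is expressible in $L_{\kappa\kappa}$, the category $\ck$ is closed under ultraproducts. We regard $M$ as a subobject of its ultrapower $M^W$. A large object has arbitrarily big ultrapowers. An ultraproduct of structures whose cardinalities are bounded below $\kappa$ is isomorphic to almost all of its factors.

(4) Morphisms $f_B:B\to P$, given for all small subobjects $B\subseteq N$ containing a fixed small set, induce a morphism $N\to P^W$, $x\mapsto[f_B(x)]$. Here $W$ is a fine ultrafilter on the set of these subobjects.
\end{rem}

Let $\Lin$ be the category of linear orders and embeddings.

\begin{lemma}\label{EM}
Let $a_\alpha$, $\alpha<\kappa$, be tuples of the same small length in an object $N$. There are a functor $E:\Lin\to\ck$ preserving directed colimits and small objects, a tuple $x$ in $E(1)$, a large set $H\subseteq\kappa$, and a morphism $E(H)\to N$ which sends the copy $x_\alpha$ of $x$ to $a_\alpha$ for every $\alpha\in H$.
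\end{lemma}
\begin{proof}
For finite $s\subseteq\kappa$ choose subobjects $N_s$, increasing with $s$, with $a_\alpha$ in $N_{\{\alpha\}}$ and with cardinalities bounded below $\kappa$. Enumerate each of them. By Rowbottom's theorem there is a large $H$ such that, for $s\subseteq H$, the isomorphism type of the enumerated diagram $(N_t)_{t\subseteq s}$, together with the tuples $a_\alpha$, depends only on $|s|$. This defines $E$ on finite orders. Extend it by directed colimits.
\end{proof}

\begin{lemma}\label{commute}
{\rm (1)} If $(M_\alpha)_{\alpha<\delta}$ is a chain with $\delta<\kappa$, then $(\bigvee M_\alpha)^W=\bigvee M_\alpha^W$.

{\rm (2)} If $E$ is as in \ref{EM}, then $E(I)^W\cong E(I^W)$.
\end{lemma}
\begin{proof}
(1) There is $\theta<\kappa$ such that every element of $\bigvee M_\alpha$ lies in $\bigvee C_\alpha$ for a chain $C_\alpha\subseteq M_\alpha$ with $|\bigvee C_\alpha|\leq\theta$. Given an element of the ultrapower, choose such a chain in each coordinate. By \ref{size}(3), the ultraproduct of these chains with their colimits is again a chain with its colimit. So the element lies in $\bigvee M_\alpha^W$.

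(2) A small suborder $J$ of $I^W$ embeds in $I$ in almost every coordinate. This gives compatible morphisms $E(J)\to E(I)^W$, hence a morphism $E(I^W)\to E(I)^W$. It is surjective by the argument of (1), because every element of $E(I)$ comes from a suborder of cardinality less than $\lambda$.
\end{proof}

For the rest of this section and in the next two, $\ck$ is unboundedly categorical and $\kappa$ suits $\ck$. The following result is modelled on \cite{MS}.

\begin{propo}\label{pure}
{\rm (1)} There is a functor $E$ as in \ref{EM} such that every large object embeds in $E(\alpha)$ for some ordinal $\alpha$.

{\rm (2)} If $M\subseteq N$ is large and $B\subseteq N$ is a small subobject, there is a morphism $B\to M$ fixing $B\cap M$.
\end{propo}
\begin{proof}
Let $\ck$ be $\theta$-categorical, with $\theta\geq\kappa$.

(1) Apply \ref{EM} to $\kappa$ distinct elements. For big $\beta$, the object $E(\beta)$ contains the object of size $\theta$. Let $N$ be large. Each small subobject of $N$ lies in a subobject of size $\theta$ of a big ultrapower of $N$, and so embeds in $E(\beta)$. Hence $N$ embeds in $E(\beta)^W\cong E(\beta^W)$ for some $W$, and $\beta^W$ is well ordered.

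(2) Call a small subset $a$ of an object $P$ \textit{closed in $P$} if every small subobject containing $a$, in any extension of $P$, maps to $P$ over $a$. It is then closed in every extension of $P$. Every object $P$ has an extension in which all small subsets of $P$ are closed. To get it, list the requirements that a given small object embed over a given small subset of $P$, and build a continuous chain which meets each requirement in turn whenever this is possible.

Suppose that $P$ has size $\theta$. By (1), the extension just found may be taken to be $E(\alpha)$. Then $P\subseteq E(S)$ for some $S\subseteq\alpha$ with $|S|\leq\theta$. Form a well order $I$ by inserting a copy of $\kappa$ immediately below each point of $\alpha$, and another one at the top. Let $S'\subseteq I$ consist of $S$, the copies below its points, and the top copy. If $J\subseteq S$ and $J\subseteq J'\subseteq I$ are small, then $J'$ embeds in $S'$ over $J$. So, for small $a\subseteq P$, every small subobject of $E(I)$ containing $a$ maps to $E(S')$ over $a$.

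It follows that $a$ is closed in $E(S')$. Indeed, let $B\supseteq a$ be a small subobject of an extension $Q$ of $E(S')$. By \ref{size}(4), $E(I)$ maps to some $Q^W$ over $a$. As $a$ is closed in $E(I)$, the object $B$ maps over $a$ to $E(I)$, and hence to $E(S')$.

Thus $P$ has a proper extension of size $\theta$ in which all its small subsets are closed. Iterate this along the ordinal $\delta$ of \ref{size}(2), whose cofinality is at least $\kappa$. We get an object of size $\theta$ all of whose small subsets are closed. By categoricity, every object of size $\theta$ has this property.

Now let $M$, $N$, $B$ be as in the statement. In a big ultrapower $M^W\subseteq N^W$, the set $B\cap M$ lies in a subobject of $M^W$ of size $\theta$. So $B$ maps to $M^W$ over $B\cap M$. By \L o\'s's theorem it maps to $M$ over $B\cap M$.
\end{proof}

For $\theta>\kappa$, an object $N$ is \textit{$\theta$-saturated} if every large object $M$ with $|M|<\theta$ maps to $N$, and every such morphism extends to every extension of $M$ of cardinality less than $\theta$.

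\begin{coro}\label{sat}
Large objects have amalgamation and joint embedding. Let $\mu>\kappa$ be strongly compact. Every object of cardinality at least $\mu$ is $\mu$-saturated. There is a unique object of cardinality $\mu$, and isomorphisms between its large subobjects of smaller cardinality extend to automorphisms.
\end{coro}
\begin{proof}
If $M\subseteq N_1,N_2$ is large, then $N_1$ maps over $M$ to some $M^W\subseteq N_2^W$, by \ref{pure}(2) and \ref{size}(4). Joint embedding follows from \ref{pure}(1). Saturation follows from these two properties and \ref{pure}(2) for $\mu$. The rest is a back-and-forth argument with colimits at limit steps.
\end{proof}

We work in an object $\bC$ whose cardinality is strongly compact and exceeds that of everything under discussion. Large objects are regarded as subobjects of $\bC$. Tuples $a$, $b$ have the same \textit{type} over a set $X$, written $a\equiv_Xb$, if an automorphism of $\bC$ fixes $X$ pointwise and sends $a$ to $b$. We also call them \textit{conjugate} over $X$. Morphisms between large objects preserve types. If $N$ is $\theta$-saturated and $|H|<\theta$, a type-preserving map from a subset of $H$ to $N$ extends to a morphism $H\to N$.

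\begin{lemma}\label{types}
{\rm (1)} Tuples of a given small length have fewer than $\kappa$ types. Small tuples have at most $\kappa$ types over a set of cardinality $\kappa$.

{\rm (2)} If $M$ is large and $b\subseteq M$ is small, every small tuple has a conjugate over $b$ in $M$.

{\rm (3)} A small tuple $[a_i]$ in an ultrapower of a large object has the type of almost all $a_i$.

{\rm (4)} Let $F:\ck\to\cl$ be a functor, where $\kappa$ also suits $\cl$. Two families of elements of $\bC$ and of $F\bC$ are conjugate under an automorphism of $\bC$ as soon as all corresponding small subfamilies are.
\end{lemma}
\begin{proof}
(1) Embed $\bC$ in $E(\alpha)$ and let $S,J,J'\subseteq\alpha$. Tuples in $E(J)$ and $E(J')$ which correspond under an isomorphism $S\cup J\cong S\cup J'$ over $S$ have the same type over $E(S)$, because linear orders can be amalgamated. Now count the positions of a small set $J$ over the well order $S$, for $S=\emptyset$ and for $|S|=\kappa$.

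(2), (3) If $a\not\equiv a'$ are small then, by \ref{size}(4), some small subobject containing $a$ has no morphism to $\bC$ sending $a$ to $a'$. By (1), there is therefore a small subobject $B\supseteq a$ all of whose morphisms to $\bC$ preserve the type of $a$. For (2), choose $B$ for the tuple $ab$ and apply \ref{pure}(2). For (3), almost all $a_i$ have the same type, and the ultraproduct of corresponding copies of $B$ is a copy of $B$.

(4) Let $\sigma:\bC\to\bC^W$ be induced by automorphisms $\sigma_i$ which work for the small subfamilies, where $W$ is fine. It sends the first family to the second. This is clear for elements of $\bC$. Suppose that $F\sigma_i(y)=y'$ for almost all $i$, where $y\in FA$, $y'\in FA'$ and $A$, $A'$ are small. Choose subobjects $C_i\supseteq\sigma_iA\cup A'$ of bounded small cardinality. The equation holds in $FC_i$, and almost all cospans $A\to C_i\leftarrow A'$ are isomorphic to their ultraproduct. So $F\sigma(y)=y'$. Now restrict $\sigma$ to a large subobject supporting the first family and apply \ref{sat}.
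\end{proof}

\section{Independence}
We use the coheir relation. Proposition \ref{ind} follows \cite{MS} and \cite{BG} (see also \cite{LRV}). We include the proof because our colimits are not unions.

\begin{lemma}\label{order}
There are no tuples $c_\alpha$, $\alpha<\kappa$, of the same small length with $c_\alpha c_\beta\not\equiv c_\beta c_\alpha$ for all $\alpha<\beta$.
\end{lemma}
\begin{proof}
Otherwise apply \ref{EM} to them. For large $I$, all pairs $x_ix_j$ with $i<j$ in $E(I)$ have the same type, and it differs from that of $x_jx_i$. Let $I$ have more than $\kappa$ points and a dense subset of cardinality $\kappa$. We get more than $\kappa$ types over a set of cardinality $\kappa$, contradicting \ref{types}(1).
\end{proof}

\begin{defi}
Let $M$ be a large subobject of $\bC$. We write $A\ind_MB$, and say that $A$ is \textit{independent} from $B$ over $M$, if for all small $a\subseteq A$ and $b\subseteq M\cup B$ the tuple $a$ has a conjugate over $b$ in $M$.
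\end{defi}

This relation is invariant under automorphisms and depends only on small subsets of $A$ and $B$. It is preserved when $M$ is enlarged within $M\cup B$, and it implies $A\cap B\subseteq M$. By \ref{types}(3), for large $M\subseteq X$ we have
\begin{equation}\label{ultra}
M^W\ind_MX\quad\text{in }X^W.\tag{$*$}
\end{equation}

\begin{propo}\label{ind}
Let $M\subseteq N$ be large.
\begin{enumerate}
\item {\rm (Symmetry)} $A\ind_MB$ implies $B\ind_MA$.
\item {\rm (Uniqueness)} If $A\equiv_MA'$ are both independent from $B$ over $M$, then $A\equiv_{M\cup B}A'$.
\item {\rm (Extension)} If $A\ind_MB$, every set has a conjugate $C$ over $M\cup A$ with $A\cup C\ind_MB$.
\item {\rm (Transitivity)} $A\ind_MN$ and $A\ind_NB$ imply $A\ind_MN\cup B$.
\item {\rm (Local character)} For small $a$ there is $M_0\subseteq M$ of cardinality $\kappa$ with $a\ind_{M_0}M$.
\end{enumerate}
\end{propo}
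\begin{proof}
(1) Suppose that $a\ind_Mb$, that $m\subseteq M$, and that $b$ has no conjugate over $am$ in $M$, all these tuples being small. For $\alpha<\kappa$ choose in $M$ first a conjugate $a_\alpha$ of $a$ over $m\,b\,(b_\beta)_{\beta<\alpha}$, and then a conjugate $b_\alpha$ of $b$ over $m\,(a_\beta)_{\beta\leq\alpha}$. Then $a_\alpha b_\beta m\equiv abm$ exactly when $\alpha\leq\beta$. This contradicts \ref{order}.

We next observe that, for small $a$ and $\theta<\kappa$, there is a small $Z_\theta\subseteq M$ such that $b\equiv_{Z_\theta}b'$ implies $b\equiv_ab'$ for all $\theta$-tuples $b,b'$ in $M$. Otherwise choose $b_\alpha,b'_\alpha$ in $M$ which are conjugate over all earlier choices but not over $a$, and then a conjugate $a_\alpha$ of $a$ over $(b_\beta b'_\beta)_{\beta\leq\alpha}$ in $M$. Now $a_\alpha b_\beta\equiv a_\alpha b'_\beta$ exactly when $\alpha<\beta$, again contradicting \ref{order}.

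(2) Let $a,a'$ be corresponding small subtuples and let $b$ be a $\theta$-tuple in $M\cup B$. By (1) there are $b_1,b_2$ in $M$ which are conjugate to $b$ over $aZ_\theta$ and over $a'Z_\theta$, respectively. Then $ab\equiv ab_1\equiv ab_2\equiv a'b_2\equiv a'b$. Apply \ref{types}(4).

(3) Every extension of $M$ embeds over $M$ in some $M^W$. By \eqref{ultra}, every set therefore has a conjugate over $M$ which is independent from $B$. Apply this to the union of $A$ and the given set, and move the copy of $A$ back to $A$ by (2).

(4) Take $A'\equiv_MA$ with $A'\ind_MN\cup B$ and apply (2) twice.

(5) Let $M_0$ contain all $Z_\theta$. Given small $b\subseteq M$ and $m\subseteq M_0$, let $\theta$ be the length of $bm$. A conjugate of $b$ over $mZ_\theta$ in $M_0$ is conjugate to $b$ over $am$. So $M\ind_{M_0}a$.
\end{proof}

\begin{rem}\label{LS}
Let $G\subseteq H$ be large. A pair of large objects $G_0\subseteq H_0$ is an \textit{independent subpair} if $G_0\subseteq G$, $H_0\subseteq H$ and $H_0\ind_{G_0}G$. If $\chi^{<\kappa}=\chi$, every subset of $H$ of cardinality at most $\chi$ lies in an independent subpair of cardinality at most $\chi$. This follows by closing under \ref{ind}(5) in $\kappa$ steps.
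\end{rem}

We do not know in advance that independence is preserved by directed colimits. The next two results are substitutes.

\begin{lemma}\label{limit}
Let $G_\alpha\subseteq H_\alpha$, $\alpha\leq\delta$, be continuous chains of large objects with $H_\alpha\ind_{G_\alpha}G_{\alpha+1}$ for all $\alpha<\delta$. Then $H_0\ind_{G_0}G_\delta$.
\end{lemma}
\begin{proof}
Choose $W$ so that $|G_0^W|$ exceeds a strongly compact cardinal above $|H_\delta|$. We construct compatible morphisms $f_\alpha:H_\alpha\to G_\alpha^W$ fixing $G_\alpha$. By \eqref{ultra} and uniqueness, the map $f_\alpha\cup\id_{G_{\alpha+1}}$ preserves types. So \ref{sat} provides $f_{\alpha+1}$, and it also provides $f_0$. At limits take colimits. Now $f_\delta$ fixes $G_\delta$ and sends $H_0$ into $G_0^W$, so \eqref{ultra} applies.
\end{proof}

A \textit{filtration} of an object of cardinality $\chi^+$ is a continuous $\chi^+$-chain of subobjects of cardinality $\chi$ which covers it. Any two agree on a club, that is, on a closed unbounded set. The idea of the following proof goes back to Jarden \cite{Ja}.

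\begin{propo}\label{club}
Let $\chi^\kappa=\chi$, and let $\bG\subseteq\bH$ have cardinality $\chi^+$ and filtrations $(G_\alpha)$, $(H_\alpha)$. Then $H_\delta\ind_{G_\delta}\bG$ for a club of $\delta<\chi^+$.
\end{propo}
\begin{proof}
Let $W$ be a fine ultrafilter on the set of small subsets of $\kappa$. For any large $N$, every element has a conjugate over $N$ in $N^W$. This follows from local character, \ref{size}(4), \eqref{ultra} and uniqueness.

Hence there is a continuous chain $\bN^\xi$, $\xi<\chi^+$, in $\bC$ such that $\bN^0=\bG$ and $\bN^{\xi+1}$ is a copy of $(\bN^\xi)^W$ over $\bN^\xi$ containing the $\xi$-th element of $\bH$. Choose filtrations $(N^\xi_\alpha)_\alpha$ of the $\bN^\xi$. As $W$ lives on a set of cardinality $\kappa$, we have $(\bN^\xi)^W=\bigcup_\alpha(N^\xi_\alpha)^W$. By diagonal intersection, the following hold for a club of limit ordinals $\delta$:
\begin{itemize}
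\item $(N^\xi_\delta)_{\xi<\delta}$ is a continuous chain starting with $G_\delta$,
\item $N^{\xi+1}_\delta\subseteq(N^\xi_\delta)^W$ for all $\xi<\delta$,
\item $H_\delta\subseteq\bigvee_{\xi<\delta}N^\xi_\delta$.
\end{itemize}
By \eqref{ultra} and symmetry, \ref{limit} applies to the chains $N^\xi_\delta\subseteq\bN^\xi$, $\xi<\delta$, and their colimits. It gives $\bG\ind_{G_\delta}H_\delta$.
\end{proof}

\section{Continuous types}
\begin{defi}
Let $q$ be the type of a small tuple over a large object $M_0$. For $X\supseteq M_0$, a realization $a$ of $q$ is \textit{free} over $X$ if $a\ind_{M_0}X$.

The type $q$ is \textit{continuous} if it has no realization in $M_0$ and if a realization which is free over all members of a directed family is free over its colimit.

An extension $M\subseteq N$, where $M\supseteq M_0$, is \textit{orthogonal} to $q$ if every realization of $q$ which is free over $M$ is free over $N$.
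\end{defi}

\begin{rem}\label{orth}
(1) It suffices to check continuity for chains (as in \cite{AR}, 1.7). It is automatic for chains of cofinality at least $\kappa$. We may always enlarge $M_0$, replacing $q$ by the type of a free realization.

(2) Extensions orthogonal to $q$ are closed under composition. If $M\subseteq N$ is orthogonal to $q$, so is every independent subpair $M'\subseteq N'$ with $M'\supseteq M_0$. Indeed, let $a$ be free over $M'$. Move $a$ over $N'$ so that $a\cup N'\ind_{M'}M$. Then $a$ is free over $M$, hence over $N\supseteq N'$.
\end{rem}

Let $\Met$ be the category of complete metric spaces of diameter at most $1$ and nonexpanding maps. We say that $\ck$ is \textit{metric} if it has a faithful functor $U:\ck\to\Met$ which preserves directed colimits and sends all morphisms to isometric embeddings. Then $U(\bigvee M_i)$ is the closure of $\bigcup UM_i$, and each point of $UX$ comes from a small subobject of $X$. The metric is used only in the following proposition.

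\begin{propo}\label{cont}
Let $\ck$ be metric, let $M\subseteq N$ with $|M|\geq\kappa^*$, and let $A\not\subseteq M$ be a small subobject of $\bC$. Suppose that every conjugate of $A$ over $M$ is independent from $N$ over $M$. Then $M\subseteq N$ is orthogonal to a continuous type over a subobject of $M$ of cardinality $\kappa$.
\end{propo}
\begin{proof}
There is a point $e\in UA\setminus UM$. Otherwise, as $U$ is faithful, every automorphism fixing $M$ would fix $A$. By extension we would get $A\ind_MA$, and so $A\subseteq M$.

Choose $M_0\subseteq M$ of cardinality $\kappa$ with $A\ind_{M_0}M$. Call an object $X\supseteq M_0$ \textit{almost free} if for every $\varepsilon>0$ there is an automorphism $\sigma$ fixing $M_0$ such that
$$
\sigma A\ind_{M_0}X\quad\text{and}\quad d(\sigma e,e)<\varepsilon.
$$
We need three properties of this notion.

(a) \textit{If $X$ is almost free then $A\not\subseteq X$.} Let $\sigma$ be as above and $x\in UX$. By symmetry, a small subobject supporting $x$ has a conjugate over $\sigma A$ in $M_0$. So $d(\sigma e,x)\geq d(\sigma e,UM_0)=d(e,UM_0)$. Letting $\varepsilon$ tend to $0$, we get $d(e,UX)\geq d(e,UM_0)>0$.

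(b) \textit{If $X$ is almost free, $X\subseteq X'$ and $A\ind_XX'$, then $X'$ is almost free.} Given $\sigma$ for $X$, extension provides $\tau$ fixing $X\cup A$ with $\tau\sigma A\ind_XX'$. By transitivity, $\tau\sigma$ works for $X'$.

(c) \textit{The colimit $X$ of a chain of almost free objects $X_\alpha$, $\alpha<\delta$, with $\delta<\kappa$, is almost free.} Some copy of an ultrapower $X^W$ over $X$ contains $A$. By \ref{commute}(1) and \eqref{ultra}, there is therefore a chain $(Y_\alpha)_{\alpha<\delta}$ with
\begin{equation}\label{approx}
A\subseteq\bigvee Y_\alpha\quad\text{and}\quad Y_\alpha\ind_{X_\alpha}X.\tag{$**$}
\end{equation}
Choose $\alpha$ and $e'\in UY_\alpha$ with $d(e,e')<\varepsilon$, and let $\sigma$ work for $X_\alpha$ and $\varepsilon$. There is $\tau$ fixing $X_\alpha\cup Y_\alpha$ with $\tau\sigma A\ind_{X_\alpha}X$. Then $\tau\sigma A\ind_{M_0}X$. Since $\tau$ fixes $e'$, we have $d(\tau\sigma e,e)<3\varepsilon$.

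We claim that there is an almost free $X$ of cardinality $\kappa$ such that $A\ind_XX'$ for every almost free $X'\supseteq X$. Otherwise, let $\delta<\kappa$ be a regular cardinal above $|A|$ and $\lambda$. Starting with $M_0$ and using (c), we get a $\delta$-chain of almost free objects $X_\alpha$ of cardinality $\kappa$ such that $A\ind_{X_\alpha}X_{\alpha+1}$ always fails. For this chain the colimit in \eqref{approx} is a union. So $A\subseteq Y_\alpha$ for some $\alpha$, a contradiction.

Let $q$ be the type of $A$ over this $X$. By (b) and the choice of $X$, an extension $X'$ of $X$ is almost free if and only if $A$ is free over $X'$. So $q$ is continuous, by (a) and (c).

By uniqueness and transitivity, our hypothesis says that every conjugate of $A$ over $M_0$ which is independent from $M$ over $M_0$ is independent from $N$ over $M_0$. This property is unaffected if we move $X$, $A$ and $e$ by an automorphism fixing $M_0$. As $M$ is $\kappa^*$-saturated, we may thus assume that $X\subseteq M$, and then that $A$ is any given realization of $q$ which is free over $M$. Now $M$ is almost free. By the property just stated, so is $N$. Hence $A$ is free over $N$.
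\end{proof}

\section{Dominated pairs}
All categories in this section are unboundedly categorical. Sections 2 and 3 therefore apply to each of them.

\begin{defi}
A functor $F:\cl'\to\cl$ is \textit{lifting} if there is a cardinal $\theta$ with the following property. Whenever $\bG$ in $\cl'$ has strongly compact cardinality $\mu\geq\theta$, we have $|F\bG|=\mu$ and, for every $G\subseteq\bG$ with $\theta\leq|G|<\mu$, each automorphism of $F\bG$ fixing $FG$ is the image of an automorphism of $\bG$ fixing $G$.
\end{defi}

Lifting functors are closed under composition. Being accessible, they preserve the property of having cardinality less than $\mu$, for all sufficiently large strongly compact $\mu$.

\begin{lemma}\label{preserve}
Let $F:\cl'\to\cl$ be lifting, and fix cardinals suiting $\cl'$ and $\cl$. For all sufficiently big $M$, and all extensions $N$, $X$ of $M$, the relation $N\ind_MX$ implies $FN\ind_{FM}FX$.
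\end{lemma}
\begin{proof}
By extension we may assume that $|X|$ is strongly compact and greater than $|N|$. An automorphism of $FX$ fixing $FM$ lifts to an automorphism of $X$ fixing $M$. By uniqueness, the latter extends to an automorphism of $\bC$ fixing $N$. So automorphisms of $FX$ fixing $FM$ preserve types over $FN$.

Let $a\subseteq FN$ and $b\subseteq FX$ be small. Choose $M_1$ with $FM\subseteq M_1\subseteq FX$, $|M_1|<|FX|$ and $a\ind_{M_1}FX$. There is $b'\equiv_{FM}b$ in $FX$ with $b'\ind_{FM}M_1$. By symmetry and transitivity, $b'\ind_{FM}a$. Since $b'\equiv_{FN}b$, we get $b\ind_{FM}a$.
\end{proof}

Fix a continuous type $q$ over an object $M_0$ of $\ck$, and let $\ck_0$ be the category of objects under $M_0$. By \ref{sat}, it is unboundedly categorical, and its projection to $\ck$ is lifting. Let $B:\cl\to\ck_0$ be a lifting functor. We now let $\kappa$ be a cardinal which suits $\cl$ and is so big that the lifting property and \ref{preserve}, for the composite $\cl\to\ck$, apply to all large objects. We call such a $\kappa$ \textit{admissible}. Freeness is always meant in $\ck$.

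\begin{defi}
A \textit{marked pair} $(G,H)$ in $\cl$ consists of large objects $G\subseteq H$ and a realization $a$ of $q$ in $BH$ which is free over $BG$. Morphisms of marked pairs are commutative squares preserving the mark $a$.

The pair is \textit{dominated} if $H\ind_GX$ for every $X\supseteq G$ such that $a$ is free over $BX$.
\end{defi}

By a pair of cardinality $\chi$ we mean one both of whose components have cardinality $\chi$. A marked pair $(G,H)$ is dominated if each small subset of $H$ lies in a dominated subpair.

\begin{lemma}\label{dom}
{\rm (1)} If $\chi^{<\kappa}=\chi$, there is a dominated pair of cardinality $\chi$.

{\rm (2)} An independent subpair of a dominated pair is dominated if it contains the mark.

{\rm (3)} Let $(G,H)$ and $(G_1,H_1)$ be marked pairs, with $G,H$ $\theta$-saturated and $|H_1|<\theta$. Every morphism $g:G_1\to G$ extends to a morphism of marked pairs. The extension may be prescribed on a dominated subpair $(G_0,H_0)$ of $(G_1,H_1)$, by any morphism of marked pairs agreeing with $g$ on $G_0$.
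\end{lemma}
\begin{proof}
(1) Suppose that there is none. Build a continuous chain of marked pairs $(G_\alpha,H_\alpha)$, $\alpha<\chi^+$, of cardinality $\chi$ such that $H_\alpha\ind_{G_\alpha}G_{\alpha+1}$ always fails. The colimits are marked pairs because $q$ is continuous. By local character there is $\delta$ of cofinality $\kappa$ with $H_\delta\ind_{G_\delta}\bigcup_\alpha G_\alpha$, a contradiction.

(2) Let $(G_0,H_0)$ be such a subpair of $(G,H)$, and let $a$ be free over $BX$, where $X\supseteq G_0$. Take an object $N\supseteq H_0\cup X$. After moving $N$ over $H_0$ we have $N\ind_{G_0}G$, and hence $G\ind_XN$. By extension there is an object $X'\supseteq X\cup G$ with $X'\ind_XN$. By \ref{preserve} and transitivity, $a$ is free over $BX'$. So $H\ind_GX'$, and $H_0\ind_{G_0}X'$ by transitivity.

(3) Extend $g$ to an automorphism of $\bC$. The image of the mark of $H_1$ and the mark of $H$ are conjugate over $BgG_1$, by uniqueness. As $B$ is lifting, we may assume that they are equal. By saturation, we can move the image of $H_1$ into $H$ over a subobject which contains $gG_1$ and supports the mark.

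If $f:(G_0,H_0)\to(G,H)$ is prescribed, domination gives $H_0\ind_{G_0}G_1$ and $fH_0\ind_{fG_0}gG_1$. So $f\cup g$ preserves types, and it extends to $H_1$.
\end{proof}

The next result allows us to iterate the passage to dominated pairs. The interleaving of chains in its proof is familiar from the theory of limit models.

\begin{propo}\label{colim}
Dominated pairs $(G,H)$ with $|G|\geq\kappa^*$ are closed under directed colimits.
\end{propo}
\begin{proof}
Let $\chi<\kappa^*$ be a singular strong limit cardinal of cofinality $\kappa^+$. Then $\chi^\kappa=\chi$ and $2^\chi=\chi^+$. So a dominated pair of cardinality $\kappa^*$ has an independent subpair $\mathbf P$ of cardinality $\chi^+$ which contains the mark and has $\chi^+$-saturated components. By \ref{club} and \ref{dom}(2), $\mathbf P$ is the union of a \textit{continuous} chain of dominated pairs $P_\gamma$, $\gamma<\chi^+$, of cardinality $\chi$.

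It suffices to treat a chain $(G_\alpha,H_\alpha)_{\alpha<\delta}$ with $\delta$ regular. Its colimit $(G,H)$ is marked because $q$ is continuous. We must put a given small $c\subseteq H$ into a dominated subpair. This is clear if $\delta\geq\kappa$. Otherwise $c\subseteq\bigvee C_\alpha$ for a chain of small subobjects $C_\alpha\subseteq H_\alpha$.

We construct increasing ordinals $\gamma_\alpha$ and compatible morphisms $f_\alpha:P_{\gamma_\alpha}\to(G_\alpha,H_\alpha)$ whose images contain $C_\alpha$. At step $\alpha>0$, the earlier morphisms induce $f:P_\gamma\to(G_\alpha,H_\alpha)$, where $\gamma=\sup_{\beta<\alpha}\gamma_\beta$. At step $0$, take any such $f$ with $\gamma=0$. Let $Q$ be a dominated subpair of $(G_\alpha,H_\alpha)$ of cardinality $\chi$ containing $C_\alpha$ and the image of $f$. By \ref{dom}(3), $f^{-1}$ extends to a morphism $h:Q\to\mathbf P$. Its image lies in some $P_{\gamma_\alpha}$. Since $G_\alpha$ and $H_\alpha$ are $\kappa^*$-saturated, $h^{-1}$ extends in turn to the required $f_\alpha$.

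The colimit of the $f_\alpha$ embeds some $P_\gamma$ in $(G,H)$, and its image contains $c$.
\end{proof}

\begin{coro}\label{unique}
Let $(\bG,\bH)$ and $(\bG',\bH')$ be dominated pairs of strongly compact cardinality $\mu>\kappa^*$. Every isomorphism $\bG\to\bG'$ extends to an isomorphism of marked pairs. The extension may be prescribed, compatibly, on a dominated subpair whose components have cardinality less than $\mu$.
\end{coro}
\begin{proof}
Go back and forth between dominated subpairs with components of cardinality in $[\kappa^*,\mu)$, always following the given isomorphism on the first component. Use \ref{LS} and \ref{dom} at successor steps, and \ref{colim} at limits.
\end{proof}

\begin{propo}\label{lift}
Let $F:\cl'\to\cl$ be lifting, and define marked pairs in $\cl'$ by means of $BF$. For every sufficiently big admissible cardinal $\kappa$ for $\cl'$, the following hold.

{\rm (1)} $F$ preserves dominated pairs.

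{\rm (2)} Let $(\bG,\bH)$ be a dominated pair in $\cl'$ of strongly compact cardinality $\mu>\kappa^*$. Let $\psi$ be an automorphism of $F\bH$ fixing $F\bG$ and the mark. Then $\psi=F\sigma$ for an automorphism $\sigma$ of $\bH$ fixing $\bG$.

{\rm (3)} In {\rm (2)}, suppose that $(G,H)$ is a dominated subpair with $\kappa^*\leq|G|\leq|H|<\mu$ and that $\psi$ fixes $FH$. Then $\sigma$ can be chosen to fix $H$.
\end{propo}
\begin{proof}
We take $\kappa$ so big that the lifting property and \ref{preserve} for $F$ apply to all large objects, and that \ref{colim} applies in $\cl$ to pairs of cardinality $\kappa$. We use $F\bC$ as the ambient object of $\cl$.

(1) Let $(G,H)$ be dominated, and let $a$ be free over $BX$, where $X\supseteq FG$. Choose $G'\supseteq G$ with $FG'\supseteq X$. A realization of $q$ which is free over $BFG'$ is conjugate to $a$ over $BX$. Lift a witnessing automorphism first over $X$ and then over $G$, and apply it to $G'$. In this way we may assume that $a$ is free over $BFG'$. Then $H\ind_GG'$, and $FH\ind_{FG}X$ by \ref{preserve}.

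For (2) and (3), let $\Gamma$ be the group of automorphisms of $F\bH$ fixing $F\bG$ and the mark. Say that $Y\subseteq F\bH$ \textit{controls} $c\subseteq\bH$ if every $\psi\in\Gamma$ fixing $Y$ is the restriction of $F\tau$ for an automorphism $\tau$ of $\bC$ fixing $\bG\cup c$.

I. \textit{Every small $c$ is controlled by a set of cardinality $\kappa$.} Suppose not. Using \ref{types}(4), \ref{dom}(2) and \ref{colim}, build a continuous chain $(X_\alpha,Y_\alpha)$, $\alpha\leq\kappa$, of dominated subpairs of $(F\bG,F\bH)$ of cardinality $\kappa$. Along with it, choose $\psi_\alpha\in\Gamma$ fixing $Y_\alpha$ and small tuples $d_\alpha\subseteq\bG$, $y_\alpha\subseteq F\bH$ such that $Y_{\alpha+1}$ contains $y_\alpha$ and $\psi_\alpha y_\alpha$, and
$$
(c,d_\alpha,y_\alpha)\ \text{ and }\ (c,d_\alpha,\psi_\alpha y_\alpha)\ \text{ are not conjugate.}
$$

For $\eta\in2^\alpha$, $\alpha\leq\kappa$, we define morphisms $f_\eta:Y_\alpha\to F\bC$ which fix $X_\alpha$ and the mark, and increase with $\eta$. Start with the inclusion, and take colimits at limit steps. By domination, both $Y_\alpha$ and $f_\eta Y_\alpha$ are independent from $F\bG$ over $X_\alpha$. So $f_\eta$ extends to an automorphism $g_\eta$ of $F\bC$ fixing $F\bG$. For $\alpha<\kappa$, let $f_{\eta0}$ and $f_{\eta1}$ be the restrictions of $g_\eta$ and $g_\eta\psi_\alpha^{-1}$ to $Y_{\alpha+1}$. Put
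$$
z_\eta=f_{\eta0}(y_\alpha)=f_{\eta1}(\psi_\alpha y_\alpha).
$$
As $2^{<\kappa}=\kappa$, there is a subobject $Z\subseteq\bC$ of cardinality $\kappa$ containing all $d_\alpha$ and such that $FZ$ contains all $z_\eta$.

For $\nu\in2^\kappa$, lift $g_\nu$ to an automorphism of $\bC$ fixing $\bG$, and let $c_\nu$ be the image of $c$. Suppose that $\nu$ extends $\eta0$ and $\nu'$ extends $\eta1$, where $\eta\in2^\alpha$. Then $(c_\nu,d_\alpha,z_\eta)$ and $(c_{\nu'},d_\alpha,z_\eta)$ are conjugate, respectively, to the two triples above. So the $c_\nu$ have $2^\kappa$ different types over $Z$, contradicting \ref{types}(1).

II. \textit{If $(G,H)$ is a dominated subpair with $\kappa^*\leq|G|\leq|H|<\mu$, then $FH$ controls $H$.} By \ref{types}(4), it suffices to show that $FH$ controls each small $c\subseteq H$. Put $c$ into a dominated subpair $(G_0,H_0)$ of $(G,H)$ of cardinality $\kappa$. By I, this lies in a dominated subpair $(G_1,H_1)$ of $(\bG,\bH)$ of cardinality $\kappa$ such that $FH_1$ controls $c$. By \ref{dom}(3), $(G_1,H_1)$ maps to $(G,H)$ over $(G_0,H_0)$. By \ref{sat} and \ref{unique}, this morphism extends to an automorphism of the marked pair $(\bG,\bH)$. The automorphism fixes $c$, so it carries $FH_1$ to a subset of $FH$ which controls $c$.

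III. We now construct $\sigma$ by a back-and-forth argument. An approximation is a morphism $f:H\to\bH$, for a subpair $(G,H)$ as in II, such that $f$ fixes $G$ and $Ff$ agrees with $\psi$. Approximations are closed under colimits of chains of length less than $\mu$, by \ref{colim}.

Given $f$, extend it by \ref{unique} to an automorphism $\rho$ of $\bC$ which preserves $\bH$ and fixes $\bG$. Then $(F\rho)^{-1}\psi$ belongs to $\Gamma$ and fixes $FH$. Applying II and composing with $\rho$, we get an automorphism $\tau$ of $\bC$ which fixes $\bG$, extends $f$ and induces $\psi$ on $F\bH$.

Let $(G',H')\supseteq(G,H)$ be another subpair as in II. Choose a subobject $Z\subseteq\bH$ with $|Z|<\mu$, $Z\supseteq G'\cup fH$ and $FZ\supseteq\psi FH'$. By saturation, some automorphism $\pi$ fixing $Z$ sends $\tau H'$ into $\bH$. The restriction of $\pi\tau$ to $H'$ is an approximation extending $f$. The backward step is the same argument for $f^{-1}$ and $\psi^{-1}$.

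For (3), start with the inclusion of $H$. For (2), the lifting property gives an automorphism $\tau$ of $\bC$ which fixes $\bG$ and induces $\psi$. The preceding paragraph then yields a first approximation.
\end{proof}

\section{Categoricity}
\begin{propo}\label{unidim}
Let $\ck$ be metric and unboundedly categorical, and let $\kappa$ suit $\ck$. Let $M\subsetneq N$ with $|M|\geq\kappa^{**}$, and let $A\not\subseteq M$ be a small subobject of $\bC$. Then some conjugate of $A$ over $M$ is not independent from $N$ over $M$.
\end{propo}
\begin{proof}
Suppose not.

I. By \ref{cont}, $M\subseteq N$ is orthogonal to a continuous type $q$ over some $M_0\subseteq M$ of cardinality $\kappa$. By \ref{LS} and \ref{orth}(2), we may replace $M\subsetneq N$ by a pair of cardinality $\kappa^{**}$ with the same property. Let $\ck_0$ be as in Section 5. The cardinal $\kappa^*$ is admissible for its identity functor. By \ref{dom}(1) and \ref{sat}, there is a dominated pair $(M,P)$ in $\ck_0$ of cardinality $\kappa^{**}$.

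The mark of $P$ is free over every conjugate $N'$ of $N$ over $M$, and so $N'\ind_MP$. (Independence for $\kappa^*$ implies independence for $\kappa$. Over objects of cardinality at least $\kappa^*$ the two agree, by extension and uniqueness.) Hence \ref{cont} applies to $M\subseteq P$ and to any small subobject of $N$ not contained in $M$. Thus $M\subseteq P$ is orthogonal to a continuous type $p$. Enlarge $M_0$ within $M$ so that both types are over $M_0$.

\textit{Every dominated pair in $\ck_0$ is orthogonal to $p$.} It suffices to show this for dominated pairs of cardinality $\kappa^*$, since they cover all small subsets. Such a pair embeds in $(M,P)$ by \ref{dom}(3). Its image is an independent subpair, by domination, and \ref{orth}(2) applies.

II. Let $\Delta_n$ be the full subcategory of $\Lin$ on the ordinals $0,\dots,n$. An \textit{$n$-diagram} is a functor $G:\Delta_n\to\ck_0$, equipped for $n\geq1$ with a tuple $a$ in $G(1)$ of the length of $q$. The $n$-diagrams form an accessible category in which directed colimits are computed objectwise.

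An $(n+1)$-diagram $G$ gives two $n$-diagrams. One is its restriction $RG$. The other is its shift $SG$, obtained by composing $G$ with the functor which adds a last point; the tuple of $SG$ is the copy of $a$ in $G(2)$ at the first point. There is a natural morphism $RG\to SG$. Conversely, for $n\geq1$, let $u:G\to H$ be a morphism of $n$-diagrams such that $RH=SG$ and $Ru$ is the natural morphism. Then $u$ comes from a unique $(n+1)$-diagram, whose value at $n+1$ is $H(n)$. Indeed, an embedding into $n+1$ acts through $H$ if it hits the last point, and through $G$ followed by $u$ if it does not.

We construct full subcategories $\ck_n$ of $n$-diagrams, closed under directed colimits, such that
\begin{enumerate}
\item[(a)] $\ck_n$ is accessible and unboundedly categorical,
\item[(b)] $R:\ck_n\to\ck_{n-1}$ is lifting for $n\geq1$,
\item[(c)] $G(0)\subseteq G(n)$ is orthogonal to $p$ for all $G$ in $\ck_n$.
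\end{enumerate}
Given $\ck_n$, define marked pairs in it by means of $R^n:\ck_n\to\ck_0$. Choose an admissible cardinal $\kappa_n$, with $\kappa_0=\kappa^*$. For $n\geq1$, let it be big enough for \ref{lift} with $F=R$. Let $\ck_{n+1}$ consist of the $(n+1)$-diagrams $G$ such that $(RG,SG)$, with the mark $a$ in $G(1)=SG(0)$, is a dominated pair in $\ck_n$ and $|RG|\geq\kappa_n^*$.

This class is closed under directed colimits, by \ref{colim}. Let $\nu\geq\kappa_n^*$ be a sufficiently big strongly compact cardinal. Every subset of cardinality $\nu$ of a member lies in a member of cardinality at most $\nu$. To see this, close it off in $\kappa_n$ steps under forming a subdiagram and under \ref{LS} for $(RG,SG)$, and use \ref{dom}(2). So $\ck_{n+1}$ is accessible. It also follows that, for all sufficiently big strongly compact $\mu$, a member has size $\mu$ exactly when its top object has cardinality $\mu$.

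For $G$ in $\ck_{n+1}$, the extension $G(0)\subseteq G(1)$ is a dominated pair in $\ck_0$. So it is orthogonal to $p$ by I. The same holds for $G(1)=SG(0)\subseteq SG(n)=G(n+1)$, by (c) for $\ck_n$. This proves (c).

Consequently, if $|G(n+1)|\geq\mu$ for a strongly compact $\mu>\kappa$, then $|G(0)|\geq\mu$. Otherwise, by \ref{sat}, $G(n+1)$ would contain a realization of $p$ which is free over $G(0)$, hence over $G(n+1)$. This is impossible, as $p$ has no realization in $M_0$. So, for big strongly compact $\mu$, a member $G$ of size $\mu$ gives a pair $(RG,SG)$ of cardinality $\mu$.

For $n=0$, (a) and (b) now follow from \ref{dom}(1) and \ref{unique}. Let $n\geq1$, and take a dominated pair $(\bG,\bH)$ in $\ck_n$ of cardinality $\mu$. The pair $(R\bG,R\bH)$ is dominated by \ref{lift}(1), and $(R\bG,S\bG)$ is dominated by the definition of $\ck_n$. By \ref{unique} we may identify them over $R\bG$. So $(\bG,\bH)$ defines a member of $\ck_{n+1}$ of size $\mu$.

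Let $(\bG,\bH)$ and $(\bG',\bH')$ represent two such members, and let $\varphi:\bG\to\bG'$ be an isomorphism. By \ref{unique}, it extends to an isomorphism of marked pairs $\varphi':\bH\to\bH'$. Then $\psi=(R\varphi')^{-1}S\varphi$ is an automorphism of $R\bH=S\bG$ fixing $R\bG$ and the mark. By \ref{lift}(2), $\psi=R\sigma$ for an automorphism $\sigma$ of $\bH$ fixing $\bG$. As $R(\varphi'\sigma)=S\varphi$, the morphisms $\varphi$ and $\varphi'\sigma$ form an isomorphism of $(n+1)$-diagrams. This proves (a).

Suppose that the two members coincide and that $\varphi$ fixes $RG$ for a subobject $G$ in $\ck_{n+1}$ of smaller size. Then $\varphi'$ can be chosen to fix $SG$, so that $\psi$ fixes $RSG=SRG$. By \ref{lift}(3), $\sigma$ can be chosen to fix $SG$ as well. This proves (b).

III. Let $\mu$ be a strongly compact cardinal which is big enough for all $n$. The objects of size $\mu$ in the categories $\ck_n$ restrict to one another up to isomorphism. They therefore define a functor on all finite orders. Extend it by directed colimits to $G:\Lin\to\ck_0$.

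The two copies of $a$ in $G(2)$ are distinct, because the first is free over a subobject containing the second. Hence $|G(\mu^*)|\geq\mu^*$. By \ref{sat}, $G(\mu^*)$ contains a realization $b$ of $p$ which is free over $G(0)$. By (c), $b$ is free over $G(s)$ for every finite $s\subseteq\mu^*$. Since $p$ is continuous, $b$ is free over $G(\mu^*)$. Then $b$ lies in $M_0$, a contradiction.
\end{proof}

\begin{theo}\label{main}
Assume that there is a proper class of strongly compact cardinals. Let $\ck$ be an accessible category with directed colimits which has a faithful functor $U:\ck\to\Met$ preserving directed colimits. If $\ck$ is $\theta$-categorical for arbitrarily large $\theta$, then it is $\theta$-categorical for all sufficiently large $\theta$.
\end{theo}
\begin{proof}
Let $\ck'$ have the same objects as $\ck$, and those morphisms which $U$ sends to isometric embeddings. Both $\Met$ and its subcategory of isometric embeddings are accessible, and the inclusion preserves directed colimits (see \cite{LR}). As in the proof of \cite{BR}, 4.11, the pullback $\ck'$ is accessible with directed colimits, and $\ck'\to\ck$ preserves them. Morphisms of $\ck'$ are monomorphisms in $\ck$, and isomorphisms of $\ck$ belong to $\ck'$. So $\ck'\to\ck$ reflects split epimorphisms. By \cite{BR}, 3.7 and 4.3, such a functor preserves all sufficiently big sizes. We may therefore assume that all morphisms of $\ck$ are monomorphisms and that $\ck$ is metric.

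Let $\kappa$ suit $\ck$ and put $\mu=\kappa^{**}$. Consider an object $N$ of size greater than $\theta$, where $\theta\geq\mu$. Let $M\subseteq N$ with $|M|\geq\mu$, and let $P\supseteq M$, where $M$ and $P$ have size at most $\theta$. We claim that $P$ maps to $N$ over $M$.

Place $P$ in $\bC$ and write it as a directed colimit of at most $\theta$ small subobjects. We build a continuous chain of subobjects $M_\alpha\subseteq N$ of size at most $\theta$, with compatible morphisms $f_\alpha:M_\alpha\to\bC$. We start with the inclusion of $M$, and treat the chosen small subobjects $A$ of $P$ one after another.

Suppose that $A\not\subseteq f_\alpha M_\alpha$. Choose $M_{\alpha+1}\supsetneq M_\alpha$ in $N$. By \ref{unidim}, we can choose the extension $f_{\alpha+1}$ so that $A$ is not independent from $f_{\alpha+1}M_{\alpha+1}$ over $f_\alpha M_\alpha$. By local character, this happens fewer than $\kappa^+$ times before $A$ lies in the image. So $P\subseteq f_\alpha M_\alpha$ for some $\alpha<\theta^+$, and $f_\alpha^{-1}$ maps $P$ to $N$ over $M$. This proves the claim.

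Now let $N$ and $N'$ have the same size $\nu>\mu$. They have isomorphic subobjects of size $\mu$, by \ref{sat}. Each of them is a directed colimit of $\nu$ small subobjects. A back-and-forth construction of length $\nu$, using the claim at successor steps and colimits at limits, gives $N\cong N'$. An object of size $\nu$ exists by \ref{size}(2).
\end{proof}

\begin{coro}\label{cor}
Assume that there is a proper class of strongly compact cardinals.

{\rm (1)} Shelah's Categoricity Conjecture holds for every accessible category with directed colimits which has a faithful functor to $\Set$ preserving directed colimits.

{\rm (2)} A metric abstract elementary class which is categorical in arbitrarily large density characters is categorical in all sufficiently large ones.
\end{coro}
\begin{proof}
(1) The discrete metric gives a faithful functor $\Set\to\Met$ preserving directed colimits.

(2) By \cite{LR}, such a class is an accessible category with directed colimits. These colimits are completions of unions, and the size of a sufficiently big model is its density character. Let $U$ be the underlying space, with distances truncated at $1$.
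\end{proof}

\begin{rem}
(1) If $\ck$ is metric, the threshold found above is $\kappa^{**}$ for any $\kappa$ suiting $\ck$. For a metric abstract elementary class it therefore depends only on bounds for the L\"owenheim--Skolem number and the signature.

(2) We do not know whether the large cardinals can be removed, as they are in \cite{O} for abstract elementary classes. Nor do we know whether the functor $U$ can be dropped when all morphisms are monomorphisms. For the latter it would suffice to prove \ref{cont} without a metric.
\end{rem}

\end{document}
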